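\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, fullpage, hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Xbar}{{\overline{X}}}
\newcommand{\Qbar}{{\overline{\Q}}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\defi}[1]{\textsf{#1}}

\title[Dense rational points on non-elliptic K3 surfaces]{Dense rational points on K3 surfaces with no elliptic fibration and finite automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

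\begin{document}

\begin{abstract}
Bogomolov and Tschinkel proved that rational points are potentially dense on a K3 surface that has a genus one fibration or infinitely many automorphisms. We show that density can hold in the absence of both. We write down a family of K3 surfaces of degree $2$, with six moduli, in which every member over $\Q$ has Zariski dense points over $\Q(i)$. Almost all of these members have geometric Picard rank two, no genus one fibration, and finite automorphism group. The branch curve is the preimage of a plane cubic under a net of conics. Tangent lines to the cubic pull back to curves of genus one, and for one particular cubic this family of curves acquires a section of infinite order over an elliptic base.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we give an arithmetic application of the geometry of plane sextics that admit a map of degree four to an elliptic curve. We use such sextics to construct K3 surfaces whose points over a fixed quadratic field are Zariski dense, although the surfaces have neither of the two structures normally used to propagate points. The main observation is that these surfaces are covered by singular curves of genus one, in a family whose base also has genus one.

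\subsection*{Potential density}
Skorobogatov conjectured that the rational points of a K3 surface over a number field are dense in its Brauer--Manin set~\cite{Sko09}. Berg and V\'arilly-Alvarado~\cite{BVA} showed how subtle this set can be already in degree $2$: a transcendental Brauer class of order three can make it empty. We are concerned with the other side of the conjecture, the existence of points. Since the Brauer group is finite modulo constants~\cite{SZ08}, the conjecture predicts that one rational point forces a Zariski dense set of them. In particular, rational points should always be \defi{potentially dense}, that is, Zariski dense over some finite extension.

Bogomolov and Tschinkel~\cite[Theorem~1.1]{BT00} proved potential density when the surface has, over $\Qbar$, a genus one fibration or an infinite automorphism group. This leaves out Picard rank one, and certain Picard lattices of ranks two, three and four. For the remaining surfaces, the published results are of a weaker kind. Van Luijk~\cite{vL07} and Mart\'inez-Mar\'in~\cite{MM} found surfaces of geometric Picard rank one with infinitely many rational points. Hassett and Tschinkel proved potential density for suitable symmetric powers~\cite{HT00}, and gave examples with dense points over complex function fields~\cite{HT08}. The case of K3 surfaces without a genus one fibration is listed as open in~\cite[\S1]{Gong}, and we have found no example in the literature of potential density over a number field outside the range of~\cite{BT00}.

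Our examples are the following. Put
\begin{equation}\label{eq:g}
g(U,V,W) := 4UW^2 - V(U^2 + 12UV - 12V^2).
\end{equation}
For a triple $b = (L_0,L_1,L_2) \in \A^9$ of linear forms in $x,y,z$, let $X_b \subset \PP(1,1,1,3)$ be given by
\begin{equation}\label{eq:X}
3w^2 = g\bigl(x^2 + zL_0,\ y^2 + zL_1,\ xy + zL_2\bigr).
\end{equation}
Let $B \subset \A^9$ be the open set where the right hand side defines a smooth sextic, so that $X_b$ is a K3 surface of degree $2$. Let $E'$ be the smooth projective curve with affine equation
\begin{equation}\label{eq:Eprime}
v^2 = 3t^4 + 12t^2 - 4.
\end{equation}

\begin{theorem}\label{thm:main}
The set $B$ is nonempty, and its image in the moduli space of K3 surfaces of degree $2$ has dimension six. Moreover:
\begin{enumerate}
\item Let $k$ be a number field with $E'(k) \neq \emptyset$, for instance $\Q(i)$ or $\Q(\sqrt3)$. Then $X_b(k)$ is Zariski dense in $X_b$ for every $b \in B(k)$.
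\item For all $b \in B(\Q)$ outside a thin set, the geometric Picard lattice $\Pic \Xbar_b$ has Gram matrix
\[
\begin{pmatrix} -2 & 3 \\ 3 & -2 \end{pmatrix}.
\]
For such $b$, the surface $\Xbar_b$ has no genus one fibration and $\Aut(\Xbar_b)$ is finite.
\end{enumerate}
\end{theorem}

Thin sets have density zero~\cite[\S13.1]{Serre}, so (2) holds for $100\%$ of the triples $b \in \Z^9$, ordered by height. The theorem does not reach Picard rank one, and it does not give density over $\Q$ itself. We discuss both limitations in \S\ref{sec:scope}.

\subsection*{Nets of conics}
The three quadratic forms in~\eqref{eq:X} define a map $\varphi\colon \PP^2 \to \PP^2$ of degree four, and the branch sextic of $X_b$ is the preimage of the cubic $E = \{g = 0\}$. A general tangent line to $E$ pulls back to a conic that touches the sextic at four points and crosses it at four others. The curve on $X_b$ above this conic has geometric genus one. Thus $X_b$ is dominated by a genus one fibration over $E$.

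\subsection*{Highlights}
Producing points from a section that meets the zero section is a form of the method of salient ramification of Bogomolov and Tschinkel~\cite{BT99}. Cheltsov and Tschinkel~\cite{CT26} recently applied that method to elliptic fibrations that dominate a sextic double solid without being birational to it. Three further ingredients are needed here.

\begin{enumerate}
\item K3 surfaces are covered by curves of genus one (see~\cite[\S4]{HT00}), but by Faltings' theorem such a family has only finitely many members over a number field if its base has genus at least two. On a double plane the obvious family, from the tangent lines to the sextic, has a base of genus $10$. The family of \S\ref{sec:curves} has a base of genus one.

\item Any ramified cover of $E$ has genus at least two, so a useful section must appear after an \emph{unramified} base change. We obtain one from a conic in special position with respect to the cubic~\eqref{eq:g}; see \S\ref{sec:cubic}. This prescribes $\varphi$ on a line and leaves nine coefficients free.

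\item These conditions must not force further divisor classes on the surface. We check this in \S\ref{sec:Picard} by a monodromy argument. The family acquires $D_4$ singularities in codimension one, so the usual argument with nodes has to be supplemented by a computation of periods.
\end{enumerate}

\section{Clues from points of low degree}

This section explains why sextics of this shape are the natural ones to try. It is not used in the proofs.

Let $X \to \PP^2$ be a double cover branched along a smooth sextic $D$, over a number field $k$. The simplest curves of genus one on $X$ lie over rational plane curves whose normalizations meet $D$ with odd multiplicity at exactly four points. An infinite supply of them over $k$ should therefore give infinitely many points of degree at most four on $D$. Debarre and Klassen determined when this can happen.

\begin{theorem}[{\cite[\S1 and Proposition~1]{DK}}]
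A smooth plane curve of degree $d \geq 4$ over a number field has only finitely many points of degree at most $d-2$, unless $d \leq 6$ and the curve admits, geometrically, a morphism of degree at most $d-2$ onto an elliptic curve.
\end{theorem}

Sextics are the last case in which the exception occurs. Debarre and Klassen point out the example of the Fermat sextic, which maps to the Fermat cubic by squaring coordinates. Replacing the squares by three arbitrary conics leads to the surfaces of the next section.

\section{Genus one curves from tangent lines}\label{sec:curves}

Let $k$ be a field of characteristic zero. In this section $E = \{g = 0\}$ may be any smooth plane cubic over $k$. Let $q = (q_0,q_1,q_2)$ be linearly independent quadratic forms in $x,y,z$ such that the sextic $D = \{g(q) = 0\}$ is smooth, and let $X$ be the K3 surface $3w^2 = g(q)$.

A common zero of the $q_i$ would be a singular point of $D$. Hence $q$ defines a finite morphism $\varphi\colon \PP^2 \to \PP^2$ of degree four, and $D = \varphi^{-1}(E)$ as schemes. For $P \in E$, let $\lambda_P$ be a linear form defining the tangent line at $P$, and set
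\[
S_E := \{(P,p) \in E \times X : \lambda_P(q(p)) = 0\}.
\]

\begin{prop}\label{prop:family}
The surface $S_E$ is geometrically integral and dominates $X$. The generic fiber of $S_E \to E$ is smooth wherever $w \neq 0$, and its normalization is a geometrically integral curve of genus one.
\end{prop}

\begin{proof}
Let $P$ be the generic point of $E$. The forms $\lambda$ for which the conic $\lambda(q) = 0$ is singular are the zeros of a cubic polynomial in $\lambda$. This polynomial is nonzero by Bertini's theorem. The dual curve of $E$ is irreducible of degree six, so it does not lie on a cubic. Therefore the conic $C = \{\lambda_P(q) = 0\}$ is smooth, and the curve above it on $X$ is smooth where $w \neq 0$.

Let $Q \neq P$ be the residual point of $E$ on the tangent line. There are linear forms $a$ and $c$ over $k(E)$, cutting out $Q$ and $P$ respectively on that line, with
\[
g \equiv a c^2 \pmod{\lambda_P}.
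\]
Putting $s = w/c(q)$, we see that the generic fiber is birational to the double cover $3s^2 = a(q)$ of $C$. Its branch locus is the scheme $\varphi^{-1}(Q)$. The point $Q$ moves with $P$, and $D \to E$ is generically \'etale, so $\varphi^{-1}(Q)$ consists of four distinct geometric points. The double cover is thus smooth and geometrically integral of genus one.

The divisor $S_E \subset E \times X$ has no vertical component, because $\lambda_P(q)$ never vanishes identically. So it is geometrically integral. It maps onto $X$ because every point of the plane lies on a tangent line to $E$.
\end{proof}

\section{A cubic with a special tritangent conic}\label{sec:cubic}

From now on $g$ is the form~\eqref{eq:g}. Its gradient is
\[
(\alpha,\beta,\gamma) = \bigl(4W^2 - 2UV - 12V^2,\ -U^2 - 24UV + 36V^2,\ 8UW\bigr),
\]
from which one checks that $E$ is smooth. The functions $\xi = U/V$ and $\eta = 2UW/V^2$ give the Weierstrass equation
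\begin{equation}\label{eq:W}
\eta^2 = \xi^3 + 12\xi^2 - 12\xi.
\end{equation}

We need two identities relating $E$ to the conic $W^2 = UV$, which we parametrize by $(x^2,y^2,xy)$. The first says that the conic is tritangent to $E$. Since $g = 3V(U-2V)^2 + 4U(W^2 - UV)$, we have
\begin{equation}\label{eq:tritangent}
g(x^2,y^2,xy) = 3\,y^2(x^2 - 2y^2)^2.
\end{equation}
The second concerns the intersection of the conic with a tangent line to $E$, which is given by
\begin{equation}\label{eq:quadratic}
\alpha x^2 + \gamma xy + \beta y^2 = 0.
\end{equation}
On the chart $V = 1$ of $E$ we have $4W^2 = \xi + 12 - 12/\xi$, so that
\[
\alpha = -\frac{\xi^2+12}{\xi}, \qquad \beta = -\xi^2 - 24\xi + 36, \qquad \gamma = 4\eta.
\]
Using~\eqref{eq:W}, we find
\begin{equation}\label{eq:disc}
\gamma^2 - 4\alpha\beta = \frac{12}{\xi}\bigl(\xi^4 + 8\xi^3 - 8\xi^2 - 96\xi + 144\bigr) = \frac{12}{\xi}\bigl(\xi^2 + 4\xi - 12\bigr)^2.
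\end{equation}

\begin{lemma}\label{lem:base}
The curve $E'$ of~\eqref{eq:Eprime} has genus one. The formulas $\xi = 3t^2$, $\eta = 3tv$ define a double cover $E' \to E$, and $\Q(E')$ is the splitting field of~\eqref{eq:quadratic} over $\Q(E)$. If $k$ is a number field and $E'(k) \neq \emptyset$, then $E'(k)$ is infinite.
\end{lemma}

\begin{proof}
The quartic in~\eqref{eq:Eprime} is separable, so $E'$ has genus one. By~\eqref{eq:disc}, the splitting field is obtained by adjoining $t = \sqrt{\xi/3}$. The stated substitution turns~\eqref{eq:W} into~\eqref{eq:Eprime}, and the covering involution is $(t,v) \mapsto (-t,-v)$.

The point $(\xi,\eta) = (1,1)$ lies on~\eqref{eq:W}, and its double has $\xi = 169/4$. By the Nagell--Lutz theorem it has infinite order. If $E'$ has a $k$-point, then it is an elliptic curve isogenous to $E$ over $k$, so it has positive rank.
\end{proof}

The point $(t,v) = (0,2i)$ is defined over $\Q(i)$, and the points at infinity of $E'$ are defined over $\Q(\sqrt 3)$.

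\section{Picard group computations}\label{sec:Picard}

Write $q_b = (x^2,y^2,xy) + z(L_0,L_1,L_2)$ and $f_b = g(q_b)$. Let $H$ be the pullback to $X_b$ of the class of a line. By~\eqref{eq:tritangent}, the preimage of the line $z = 0$ is the union of the two smooth rational curves
\begin{equation}\label{eq:lines}
\ell^{\pm} := \{z = 0,\ w = \pm\, y(x^2 - 2y^2)\}.
\end{equation}
For $b \in B$ they satisfy $\ell^+ + \ell^- = H$, $(\ell^\pm)^2 = -2$ and $\ell^+ \cdot \ell^- = 3$. We show that in general they span the Picard group. Until \S\ref{ss:special} we work over $\C$.

\subsection{Singular members}

\begin{lemma}\label{lem:singular}
The set $B$ is nonempty. Let $Z$ be an irreducible component of $\A^9 \setminus B$ of codimension one, and let $b \in Z$ be general. Then $f_b$ has exactly one singular point $p$, and one of the following holds.
\begin{enumerate}
\item The point $p$ is a node.
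\item The point $p$ lies in the chart $z = 1$, and in coordinates centered at $p$ we have $q_b = xu' + yu'' + (x^2,y^2,xy)$, with $u', u'' \in \C^3$ general. In particular $p$ is an ordinary triple point.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma \subset \A^9 \times \PP^2$ be the set of pairs $(b,p)$ such that $f_b$ is singular at $p$. Suppose first that $p$ lies in the chart $z=1$. After translating $p$ to the origin,
\begin{equation}\label{eq:jet}
q_b = u + xu' + yu'' + (x^2,y^2,xy),
\end{equation}
and $(b,p) \mapsto (p,u,u',u'')$ is an isomorphism $\A^9 \times \A^2 \to \A^2 \times \A^9$. The part of $\Sigma$ over this chart is the union of
\[
\Sigma_1 = \{u = 0\} \quad\text{and}\quad \Sigma_2 = \{u \neq 0,\ g(u) = dg_u(u') = dg_u(u'') = 0\}.
\]
Both are irreducible of dimension $8$. On $\Sigma_1$ the leading term of $f_b$ is $g(xu'+yu'')$, which in general has distinct linear factors. At the points of $\Sigma_2$ with $u' = u'' = 0$, the quadratic part of $f_b$ is the form in~\eqref{eq:quadratic}. By~\eqref{eq:disc} it is nondegenerate for general $u$. Hence a general point of $\Sigma_2$ gives a node.

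Suppose next that $p$ lies on $z = 0$. By~\eqref{eq:tritangent}, it is one of the three zeros of $y(x^2-2y^2)$. Put $u = q_b(p) \neq 0$ and $L = (L_0,L_1,L_2)$. Then $p$ is singular if and only if $dg_u(L(p)) = 0$. This gives three more irreducible pieces of $\Sigma$, each of dimension $8$. The restriction of $f_b$ to $z=0$ vanishes to order exactly two at $p$. Varying the coefficient of $z$ in $L$ changes the $z^2$ term in the quadratic part of $f_b$ arbitrarily, and leaves the other two terms fixed. So the general singularity is again a node.

Since $\dim \Sigma = 8$, the set $B$ is nonempty. If $b \in Z$ is general, then each $(b,p) \in \Sigma$ is a general point of one of the five pieces, and that piece is \'etale over $Z$ at $(b,p)$. Differentiating the equation $q_b(p) = 0$ on $\Sigma_1$, the equation $f_b(p) = 0$ on $\Sigma_2$, or the linear equation of the other pieces, we get
\[
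T_bZ = \{\dot L : \mu(\dot L(p)) = 0\}.
\]
Here $\mu$ is a nonzero linear form: it annihilates $u'$ and $u''$ on $\Sigma_1$, and equals $dg_u$ otherwise. This hyperplane determines the tensor $p \otimes \mu$ up to a scalar, and hence determines $p$. So the singular point is unique.
\end{proof}

\subsection{Periods near a triple point}
Let $m \subset \PP^2$ be a line transverse to $E$, spanned by vectors $u',u''$. Complete them to a basis by a vector $u_0$, and consider the smooth affine surface
\[
M : \quad 3w^2 = g(u_0 + xu' + yu''), \qquad\text{with the $2$-form}\quad \omega = \frac{dx \wedge dy}{w}.
\]
Up to isomorphism and a constant factor in $\omega$, this pair depends only on $m$.

\begin{lemma}\label{lem:periods}
For a Zariski dense set of lines $m$, there are four $2$-cycles on $M$ over which the periods of $\omega$ are linearly independent over $\Q$.
\end{lemma}

\begin{proof}
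Let $O \in E$ be a point that is not a flex. It suffices to treat all but countably many lines $m$ through $O$. Choose a coordinate on the pencil of lines through $O$. Let $e_0$ be its value at the tangent line at $O$, let $e_1,\dots,e_4$ be its values at the four other tangents through $O$, and let $e$ be its value at $m$. We may assume that these six values are finite and distinct.

Choose affine coordinates on $\PP^2 \setminus m$ in which the lines through $O$ are $x = \text{constant}$ and the tangent at $O$ is $x = 0$. After scaling $y$, the equation of $M$ is
\[
3w^2 = xy^2 + a(x)y + c(x).
\]
The roots of $a^2 - 4xc$ correspond to the four other tangents. They are therefore
\[
x_j = \kappa\,\frac{e_j - e_0}{e_j - e}, \qquad j = 1,\dots,4,
\]
for some $\kappa \neq 0$. Choose square roots $t_j$ of the $x_j$. The functions $(e_j - e)^{-1/2}$ of $e$ are linearly independent over $\C$. Hence $t_1,\dots,t_4$ are linearly independent over $\Q$ for all but countably many $e$.

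Over $x = t^2 \neq 0$, put $\zeta_\pm = ty + a/(2t) \pm \sqrt3\,w$. The fiber of $M$ is then
\[
\zeta_+\zeta_- = \frac{a^2 - 4xc}{4x}.
\]
It contains the circle $|\zeta_+| = |\zeta_-|$, which shrinks to a point at $t = \pm t_j$. On the fiber we have $dy/w = (\sqrt3/t)\,d\zeta_+/\zeta_+$. Let $t$ run from $-t_j$ to $t_j$ along a path avoiding $0$ and the other points $\pm t_i$. The circles sweep out a $2$-cycle, whose period is, up to sign,
\[
\int_{-t_j}^{t_j} \frac{2\pi i\sqrt3}{t}\cdot 2t\,dt = 8\pi i\sqrt3\; t_j. \qedhere
\]
\end{proof}

\subsection{Monodromy}
For $b \in B$, let $N_b \subset \HH^2(X_b,\Z)$ be the group of classes that remain of type $(1,1)$ under parallel transport along every path in $B$. These groups are primitive sublattices and form a local system $N$. For very general $b$ we have $N_b = \Pic X_b$. We use the standard identification of this group, with its monodromy action, with the Picard group of the geometric generic fiber, with its Galois action.

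\begin{lemma}\label{lem:monodromy}
The local system $N$ is constant.
\end{lemma}

\begin{proof}
The group $\pi_1(B)$ is generated by conjugates of small loops around the components $Z$ of Lemma~\ref{lem:singular}. Let $T$ be the monodromy of such a loop, taken in a disc transverse to $Z$ at a point where that lemma applies. Let $\Lambda \subset \HH^2$ be the image, under Poincar\'e duality, of the second homology of the Milnor fiber at the unique singular point. Then $T - 1$ takes values in $\Lambda$. It also preserves $N$, so it is enough to prove that $N \cap \Lambda = 0$.

For a node, $\Lambda = \Z\delta$ with $\delta^2 = -2$ and $\delta \cdot H = 0$. If $N \cap \Lambda \neq 0$, then $\delta \in N$ by primitivity. By Riemann--Roch one of $\pm\delta$ is then effective, contradicting the ampleness of $H$.

For an ordinary triple point, the surface has a $D_4$ singularity, so $\Lambda$ has rank at most four. We may choose the point of $Z$ so that Lemma~\ref{lem:periods} applies to the line spanned by $u'$ and $u''$. A transverse disc is given by $u = \epsilon u_0$ in~\eqref{eq:jet}. For $\epsilon > 0$, replace $(x,y,w)$ by $(\epsilon x, \epsilon y, \epsilon^{3/2}w)$. The surface becomes
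\[
3w^2 = g\bigl(u_0 + xu' + yu'' + \epsilon(x^2,y^2,xy)\bigr),
\]
and its holomorphic $2$-form becomes a constant multiple of $dx \wedge dy/w$. At $\epsilon = 0$ this equation is that of $M$. For small $\epsilon$, the four cycles of Lemma~\ref{lem:periods} deform to cycles in the Milnor fiber, and their periods tend to the periods on $M$. Thus each nonzero rational combination of the deformed cycles has nonzero period for small enough $\epsilon$. It follows that they form a basis of $\Lambda \otimes \Q$. It also follows that no nonzero element of $\Lambda$ stays of type $(1,1)$.
\end{proof}

\begin{prop}\label{prop:generic}
We have $N = \Z\ell^+ \oplus \Z\ell^-$.
\end{prop}

\begin{proof}
Let $Y \subset \A^4$ be the normal threefold $3w^2 = g(u)$. We claim that $\Cl(Y)$ is finite. The divisor $w = 0$ is integral and principal. Its complement is a $\G_m$-torsor over $\PP^2 \setminus E$, for the action $\tau\cdot(u,w) = (\tau^2u,\tau^3w)$. Hence $\Cl(Y)$ is a quotient of $\Pic(\PP^2 \setminus E) = \Z/3\Z$.

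By~\eqref{eq:jet}, the open set $z \neq 0$ in the total space of the family~\eqref{eq:X} is isomorphic to $\A^8 \times Y$, so its class group is finite. The same then holds for the complement of $\ell^+ \cup \ell^-$ in the generic fiber. Therefore the Picard group of the generic fiber has rank two. By Lemma~\ref{lem:monodromy} it has finite index in $N$. So $\Z\ell^+ \oplus \Z\ell^-$ has finite index in $N$. Its discriminant $-5$ is squarefree, and the index is one.
\end{proof}

\subsection{Members over $\Q$}\label{ss:special}
We pass to rational parameters by the method of Terasoma~\cite{Ter85} and Ellenberg~\cite{Ell04}.

\begin{cor}\label{cor:thin}
For $b \in B(\Q)$ outside a thin set, $\Pic \Xbar_b = \Z\ell^+ \oplus \Z\ell^-$. For such $b$, the surface $\Xbar_b$ has no genus one fibration and has finite automorphism group.
\end{cor}

\begin{proof}
Let $G$ be the image of the arithmetic fundamental group of $B$, acting on the second \'etale cohomology of a geometric fiber with coefficients in $\Z_2(1)$. It is a compact $2$-adic Lie group. By Hilbert irreducibility for such groups~\cite[\S10.6]{Serre}, for $b$ outside a thin set the image of $\Gal(\Qbar/\Q)$ on the cohomology of $\Xbar_b$ is all of $G$. A divisor class on $\Xbar_b$ then has finite $G$-orbit, so it becomes monodromy invariant on a finite \'etale cover of $B_\C$. By the theorem of the fixed part~\cite[\S4.1]{Deligne}, it is of type $(1,1)$ on every fiber. So it lies in $N$, and Proposition~\ref{prop:generic} gives the first claim.

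The form $-2r^2 + 6rs - 2s^2$ has discriminant $20$, which is not a square. So there is no nonzero class of square zero, and no genus one fibration. An irreducible curve of class $r\ell^+ + s\ell^-$ other than $\ell^\pm$ satisfies $3s \geq 2r$ and $3r \geq 2s$. Hence $r,s \geq 0$, and its square is nonnegative. Every automorphism therefore permutes $\ell^+$ and $\ell^-$, and fixes the ample class $H$. The automorphism group of a polarized K3 surface is finite.
\end{proof}

\section{Density of rational points}

Let $k$ be a number field, let $b \in B(k)$, and write $X = X_b$, $q = q_b$ and $f = f_b$. The forms $q_i$ are linearly independent, as one sees on the line $z=0$, so \S\ref{sec:curves} applies. Set
\[
S := S_E \times_E E'.
\]
By Proposition~\ref{prop:family} and its proof, $S$ is a geometrically integral surface that dominates $X$. The normalization $F$ of its generic fiber is a curve of genus one over $k(E')$.

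\subsection{Two sections}
The conic $\lambda_P(q) = 0$ meets the line $z = 0$ at the roots of~\eqref{eq:quadratic}. By Lemma~\ref{lem:base}, a choice of root defines a morphism $[x:y] \colon E' \to \PP^1$. It is nonconstant, since the tangent lines to $E$ have no common point. Lifting it to the curves $\ell^\pm$ of~\eqref{eq:lines} gives two sections of $S \to E'$, defined over $k$:
\[
\sigma^\pm = \bigl[\,x : y : 0 : \pm\, y(x^2 - 2y^2)\,\bigr].
\]
At the generic point of $E'$ we have $w \neq 0$. So $\sigma^+$ and $\sigma^-$ are distinct rational points of $F$.

\begin{prop}\label{prop:nontorsion}
On the elliptic curve $(F,\sigma^-)$, the point $\sigma^+$ has infinite order.
\end{prop}

\begin{proof}
We may work over $\Qbar$. Choose $P \in E$ with $\xi^2 = -12$. Then $\alpha = 0$, and $\gamma \neq 0$ because $\eta^2 = 12\xi(\xi - 2)$. So $[1:0]$ is a simple root of~\eqref{eq:quadratic}. It is the value of $[x:y]$ at one of the two points $P' \in E'$ above $P$. Both sections pass through $(P',p)$, where $p = [1:0:0:0] \in X$.

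We check that $S$ is smooth at this point. Work in the chart $x = 1$. By~\eqref{eq:tritangent} we have $\partial f/\partial y = 0$ at $p$. Since the sextic is smooth, $\partial f/\partial z \neq 0$ there. Hence $y$ and $w$ are local coordinates on $X$ at $p$, and $z$ vanishes to order at least two. It follows that $\lambda_P(q)$ has linear part $\gamma y \neq 0$. So $S$ is smooth at $(P',p)$.

Resolve the singularities of $S$ without changing its smooth locus, and contract to the relatively minimal model over $E'$. The two sections still meet on this model. Its smooth locus over $E'$ is the N\'eron model of $(F,\sigma^-)$. In characteristic zero, the kernel of multiplication by $n \geq 1$ on the N\'eron model is \'etale over the base. A torsion section that meets the zero section is therefore equal to it. Since $\sigma^+ \neq \sigma^-$, the point $\sigma^+$ has infinite order.
\end{proof}

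\subsection{The number of moduli}

\begin{lemma}\label{lem:moduli}
The nonempty fibers of the map from $B_\C$ to the moduli space of K3 surfaces of degree $2$ have dimension three.
\end{lemma}

\begin{proof}
We first show that the sextic curve $D$ determines $b$ up to finitely many choices. Up to translation on $E$, there are only finitely many morphisms $D \to E$ of degree four. Only finitely many translates of each pull $\mathcal O_E(1)$ back to $\mathcal O_D(2)$, because $\Pic^0 E \to \Pic^0 D$ has finite kernel. The morphism $\varphi|_D$ determines $q_b$ up to a scalar, and the scalar is fixed by the restriction of $q_b$ to $z = 0$.

A projective equivalence from $D$ to another sextic of the family carries one of the finitely many tritangent lines of $D$, with its points of contact, to the line $z=0$ with the three zeros of $y(x^2-2y^2)$. These equivalences lie in finitely many cosets of the group fixing the line $z=0$ pointwise. That group has dimension three and acts on $B$ with finite stabilizers.
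\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion follows from Lemmas~\ref{lem:singular} and~\ref{lem:moduli}. Part (2) is Corollary~\ref{cor:thin}.

For (1), Merel's theorem~\cite{Merel} gives an integer $n \geq 1$ that kills the $k$-rational torsion of every elliptic curve over $k$. By Proposition~\ref{prop:nontorsion}, the point $n\sigma^+$ is nonzero on $(F,\sigma^-)$, so it specializes to zero in only finitely many fibers. Thus, for all but finitely many $P' \in E'(k)$, the normalized fiber of $S$ over $P'$ is an elliptic curve of positive rank over $k$. The set $E'(k)$ is infinite by Lemma~\ref{lem:base}. Hence $S(k)$ is Zariski dense in $S$. Since $S$ dominates $X$, the set $X(k)$ is Zariski dense in $X$.
\end{proof}

\section{Scope of the construction}\label{sec:scope}

\subsection*{The ground field}
The argument cannot be run over $\Q$, because $E'(\Q_3) = \emptyset$. Indeed, $3t^4 + 12t^2 - 4$ is congruent to $2$ modulo $3$ for $t \in \Z_3$, and it has odd valuation for all other $t \in \Q_3$. The points at infinity require $\sqrt3$. The surfaces $X_b$ with $b \in B(\Q)$ do have rational points, on the curves $\ell^\pm$. Skorobogatov's conjecture therefore predicts that $X_b(\Q)$ is dense, but we do not prove this.

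\subsection*{Picard rank one}
The second divisor class in Theorem~\ref{thm:main} is needed only for the sections $\sigma^\pm$. The covering family of \S\ref{sec:curves} exists in rank one as well.

\begin{prop}
For all triples $q \in \A^{18}(\Q)$ of quadratic forms outside a thin set, $3w^2 = g(q)$ is a K3 surface of geometric Picard rank one that contains infinitely many curves of geometric genus one defined over $\Q$.
\end{prop}

\begin{proof}
The curves are supplied by Proposition~\ref{prop:family}, since $E(\Q)$ is infinite. For the Picard rank, repeat \S\ref{sec:Picard} with $\A^{18}$ in place of $\A^9$. All points of $\PP^2$ now play the same role. So $\Sigma$ has just the two pieces $\Sigma_1$ and $\Sigma_2$, each of dimension $17$, with the same general singularities as before. The tangent hyperplane $\mu(\dot q(p)) = 0$ again determines $p$. The proof of Lemma~\ref{lem:monodromy} does not depend on the quadratic terms in~\eqref{eq:jet}, so $N$ is constant. The open set $z \neq 0$ of the total space is $\A^{17} \times Y$. On the generic fiber the curve $z = 0$ is irreducible, because a general conic is transverse to $E$. Hence $N$ has rank one, and the first paragraph of the proof of Corollary~\ref{cor:thin} applies.
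\end{proof}

We make no claim about rational points on these curves.

\end{document}
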